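\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Sm}{{\mathbb S}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Nc}{{\mathcal N}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Gb}{{\mathbf G}}
\newcommand{\Hb}{{\mathbf H}}
\newcommand{\Jb}{{\mathbf J}}
\newcommand{\Kb}{{\mathbf K}}
\newcommand{\Tb}{{\mathbf T}}
\newcommand{\Wb}{{\mathbf W}}
\newcommand{\xx}{{\mathbf x}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Ys}{{\mathsf Y}}
\newcommand{\Ps}{{\mathsf P}}

\begin{document}
\title{Classification of non-radiative solutions to the 5D nonlinear wave equations without radial symmetry}
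\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Li, Shen and Wang classified radial weakly non-radiative solutions to 5D energy critical wave equations by two characteristic numbers. We determine what survives without symmetry. A solution of any size with no radiation in the region $|x|>|t|$ carries a sequence of characteristic waves, which are homogeneous free waves. This sequence determines the solution, and any finite initial part of it is attained by a solution defined near spatial infinity. The proof rests on a scale-invariant $L^{3/2}$--$L^3$ Carleman estimate outside the light cone. If radiation is only absent from $|x|>R+|t|$ with $R>0$, no classification by asymptotic behaviour is possible: both the focusing and the defocusing equation have such solutions which are nonzero in this region but have compactly supported data. As an application, every solution with a pre-compact orbit is stationary when the nonlinearity does not depend on time.
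\end{abstract}

\section{Introduction}

\paragraph{Assumptions} We study real-valued solutions of
\[
 \Box u := \partial_t^2u-\Delta u=F(t,x,u),\qquad (t,x)\in\Rm\times\Rm^5, \eqno (CP1)
\]
with data in $\dot H^1\times L^2$. The function $F$ is measurable and satisfies
\[
 |F(t,x,u)|\le\gamma|u|^{7/3},\qquad |F(t,x,u)-F(t,x,v)|\le\gamma(|u|^{4/3}+|v|^{4/3})|u-v|.
\]
No symmetry is imposed on $F$ or on $u$. For a space-time region $D$ we put
\[
 \|u\|_{Y(D)}=\|\one_Du\|_{L^{7/3}_tL^{14/3}_x},\qquad \|f\|_{Z(D)}=\|\one_Df\|_{L^1_tL^2_x}.
\]

\paragraph{Non-radiative solutions} Let $R\ge0$ and $\Omega_R=\{|x|>R+|t|\}$. Solutions in $\Omega_R$ are understood through Duhamel's formula and have finite $Y$ norm on bounded time intervals, as in \cite{LSW}. Such a solution is \emph{$R$-weakly non-radiative} if
\begin{equation}\label{nonrad}
 \lim_{t\to\pm\infty}\int_{|x|>R+|t|}|\nabla_{t,x}u(t,x)|^2dx=0,
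\end{equation}
and \emph{non-radiative} if this holds with $R=0$. These solutions are the main obstruction in the channel of energy method.

\paragraph{The radial case} Duyckaerts--Kenig--Merle \cite{DKMdecay} found the leading asymptotics of radial weakly non-radiative solutions to the focusing equation in odd dimensions. Our starting point is the following result.

\begin{theorem}[Li--Shen--Wang \cite{LSW}]\label{radial}
Let $F$ be radial in $x$. For every $\alpha\in\Rm$ there is a radial weakly non-radiative solution $u^\alpha$ such that the following holds. Each radial weakly non-radiative solution $u$ has two characteristic numbers $\alpha,\beta$, for which the data of
\[
 u-\alpha t|x|^{-3}\qquad\hbox{and}\qquad u-u^\alpha-\beta|x|^{-3}
\]
have norms $O(r^{-7/6})$ and $O(r^{-13/6})$ in $\dot H^1\times L^2(\{|x|>r\})$. All pairs $(\alpha,\beta)$ occur. Two radial $R$-weakly non-radiative solutions with the same pair agree in $\Omega_R$.
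\end{theorem}

\noindent Collot--Duyckaerts--Kenig--Merle \cite{CDKM} parametrize radial weakly non-radiative solutions of several energy critical equations, in odd and even dimensions, and construct their maximal extensions.

\paragraph{The non-radial case} C\^ote--Laurent \cite{CL} show that for the pure power in dimensions $3$ and $5$ the \emph{small} $R$-weakly non-radiative solutions form a manifold. Their chart is an orthogonal projection depending on $R$, and they ask for a description of these solutions by their behaviour at infinity. For large data, Lei--Ren--Yang \cite{LRY} prove that a nonzero global solution of the focusing equation with compactly supported data cannot satisfy \eqref{nonrad} with $R<0$, in dimensions $3$ to $5$. In dimensions $3$ and $4$ they also allow a soliton background. They identify the lack of pseudoconvexity as the obstacle to $R\ge0$. Alexakis--Shao \cite{AS} prove uniqueness theorems in $\Omega_0$ for regular solutions under pointwise decay assumptions, which are not available in the energy space.

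\paragraph{Hyperbolic exterior regions} On $\Omega_0$ let $\rho=(|x|^2-t^2)^{1/2}$, and put $D_r=\{\rho>r\}\subset\Omega_0$. For $P\ge0$ we denote by $\Nc_P$ the set of restrictions to $D_P$ of functions $u$ such that
\begin{itemize}
 \item $(u,u_t)\in C(\Rm;\dot H^1\times L^2)$, $\Box u\in Z(\Rm^{1+5})$, and \eqref{nonrad} holds with $R=0$;
 \item $\Box u=F(t,x,u)$ in $D_P$.
\end{itemize}
The class $\Nc_0$ consists exactly of the non-radiative solutions; see \eqref{tail} below. Since $\Omega_P\subset D_P$, every element of $\Nc_P$ is $P$-weakly non-radiative. We measure decay in the energy critical norm
\[
 \|w\|_{X(r)}=\|\nabla_{t,x}w(0)\|_{L^2(|x|>r)}+\|w\|_{Y(D_r)}+\|w\|_{L^4(D_r)}+\sup_{s> r}s^{-1/2}\|w\|_{L^3(s<\rho<2s)}.
\]

\paragraph{Homogeneous waves} For $n\ge1$ let $(\Ys_{n,j})_j$ be a real orthonormal basis of the spherical harmonics of degree $n-1$ on $\Sm^4$. For $0\le k\le n$ let $p_n^k$ be the associated Legendre function, normalized in $L^2(-1,1)$. The functions
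\[
 e^\pm_{k,n,j}=|x|^{-2}\rho^{\pm k}\,p_n^k(t/|x|)\,\Ys_{n,j}(x/|x|)
\]
solve the free wave equation in $\Omega_0$. For $k\ge0$ we define
\[
 \Hc_k=\Big\{h=\sum_{n\ge\max\{k,1\}}\sum_jc_{n,j}e^-_{k,n,j}:\ \|h\|_k^2:=\sum_{n,j}n^2|c_{n,j}|^2<\infty\Big\}.
\]
Its elements are homogeneous of degree $-k-2$, so $\|h\|_{X(r)}$ is a constant multiple of $r^{-k-1/2}$. Waves of this type appear in the linear theory; see \cite{CDKM,CLlinear}.

\paragraph{Goal of this work} We ask whether Theorem \ref{radial} has a counterpart without symmetry. The answer is yes for $R=0$ and no for every $R>0$.

\begin{theorem}\label{main}
Let $P\ge0$.
\begin{itemize}
 \item[(a)] If $u,v\in\Nc_P$ are distinct, then there are a unique $k\ge0$ and a unique nonzero $h\in\Hc_k$ such that
 \begin{equation}\label{expansion}
  \|u-v-h\|_{X(r)}\lesssim r^{-k-7/6},\qquad r\gg1.
 \end{equation}
 \item[(b)] Conversely, given $v\in\Nc_P$, $k\ge0$ and $h\in\Hc_k$, there exist $P'\ge P$ and $u\in\Nc_{P'}$ satisfying \eqref{expansion}.
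 \item[(c)] Put $u^{\emptyset}=0$. Inductively fix a reference solution $u^{h_0,\dots,h_k}$ by applying (b) to $v=u^{h_0,\dots,h_{k-1}}$ and $h=h_k$. Then each $u\in\Nc_P$ has a unique sequence of \emph{characteristic waves} $h_k\in\Hc_k$ such that
 \[
  \|u-u^{h_0,\dots,h_{k-1}}-h_k\|_{X(r)}\lesssim r^{-k-7/6},\qquad r\gg1,\quad k=0,1,2,\dots
 \]
 Every finite string $(h_0,\dots,h_k)$ begins the sequence of an element of some $\Nc_{P'}$. Two elements of $\Nc_P$ with the same sequence coincide in all of $D_P$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{counter}
Let $F=|u|^{4/3}u$ or $F=-|u|^{4/3}u$, and let $0<R<R'$. There is a global solution $u\in Y(\Rm^{1+5})$ of (CP1), with arbitrarily small data in $\dot H^1\times L^2$, such that
\begin{itemize}
 \item its data are supported in $\{|x|\le2R'\}$;
 \item $u$ vanishes in $\Omega_R$ for all large $|t|$, and so is $R$-weakly non-radiative;
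 \item $u$ does not vanish identically in $\Omega_{R'}$.
\end{itemize}
\end{theorem}

\noindent Thus $u$ and $0$ are different $R$-weakly non-radiative solutions which agree in $\Omega_{2R'}$. No quantity read off at spatial infinity can separate them. For $R=0$, on the other hand, Theorem \ref{main}(a) immediately gives the following, because a nonzero $h\in\Hc_k$ has nonzero homogeneous data.

\begin{corollary}\label{flat}
Let $u,v$ be non-radiative solutions of (CP1). If $\|\nabla_{t,x}(u-v)(0)\|_{L^2(|x|>r)}=O(r^{-N})$ for every $N$, then $u$ and $v$ have the same data.
\end{corollary}

\begin{remark}
In dimension $5$, Corollary \ref{flat} extends the result of \cite{LRY} quoted above to $R=0$, to rapidly decaying perturbations, and to any non-radiative background, including all travelling waves. Theorem \ref{counter} shows that $R=0$ is the exact threshold. The two theorems answer the question from \cite{CL} in the same way: behaviour at infinity describes the solutions when $R=0$ and cannot do so when $R>0$.
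\end{remark}

\begin{remark}
The radial elements of $\Hc_0$ and $\Hc_1$ are $\alpha t|x|^{-3}$ and $\beta|x|^{-3}$, and $\Hc_k$ has no nonzero radial element for $k\ge2$. The construction in (b) preserves radial symmetry. Hence every solution in Theorem \ref{radial} agrees in some $\Omega_r$ with an element of some $\Nc_P$, and the cases $k=0,1$ of \eqref{expansion} give the rates $7/6$ and $13/6$. We do not describe which \emph{infinite} sequences occur in (c).
\end{remark}

\paragraph{Ideas of the proof} We compute the non-radiative solution operator of $\Box$ in $\Omega_0$, subtract the first terms of its expansion at infinity, and prove a weighted estimate which is uniform in the number of terms. This follows the scheme of Jerison--Kenig \cite{JK} for the Laplacian. Powers of $\rho$ were used as weights in the $L^2$ estimates of \cite{AS}. Our kernel has two parts. One is a truncated fundamental solution, controlled by the Christ--Kiselev theorem. The other is controlled by an ultrahyperbolic equation on $\Sm^2\times\Sm^4$, whose conformal equivalence with a flat equation is well known \cite{KO}.

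Theorem \ref{counter} uses beams along the light rays that rule the hyperboloids $\rho=\mathrm{const}$. Tangential beams also underlie the counterexamples of Alinhac--Baouendi \cite{AB}, in which a linear potential is chosen to fit the solution. Here the equation is fixed. We cancel each error by the mean interaction of crossing beams, in the spirit of convex integration \cite{DS}, although the limit is a strong solution.

\paragraph{Structure of this work} Section 2 collects tools. Section 3 expands linear non-radiative waves at infinity, and Section 4 proves the Carleman estimate. Theorems \ref{main} and \ref{counter} are proved in Sections 5 and 6. Section 7 treats solutions with a pre-compact orbit.

\paragraph{Notations} We write $\xx=(t,x)$ and $\ell_\omega(\xx)=t+x\cdot\omega$ for $\omega\in\Sm^4$. In Sections 3 and 4 implicit constants are absolute unless a subscript indicates otherwise. In particular they do not depend on $k$.

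\section{Preliminary Results}

\paragraph{Strichartz estimates} We use the estimate \cite{GV}
\[
 \|\nabla_{t,x}w\|_{L^\infty L^2}+\|w\|_Y+\|w\|_{L^4}\lesssim\|\nabla_{t,x}w(0)\|_{L^2}+\|\Box w\|_Z.
\]
We also use that the sum $\Wb$ of the retarded and advanced solution operators of $\Box$ maps $L^{3/2}(\Rm^{1+5})$ to $L^3(\Rm^{1+5})$. By finite speed of propagation, a solution in $\Omega_0$ satisfies
\begin{equation}\label{tail}
 \|u\|_{Y(\Omega_0\cap\{T<t<T'\})}\lesssim_\gamma\|\nabla_{t,x}u(T)\|_{L^2(|x|>T)}+\|u\|^{7/3}_{Y(\Omega_0\cap\{T<t<T'\})},\qquad 0<T<T',
\end{equation}
and likewise for negative times. By a continuity argument a non-radiative solution lies in $Y(\Omega_0)$. Solving the linear equation with the same data and the source $\one_{\Omega_0}F(t,x,u)$ then shows that it belongs to $\Nc_0$.

\paragraph{Radiation fields} We recall the following facts from \cite{CLlinear,DKMprofile,LSWei}. Finite energy free waves $\phi$ correspond bijectively to radiation profiles $G\in L^2(\Rm\times\Sm^4)$, with $\|\nabla_{t,x}\phi\|_{L^2}^2=2\|G\|_{L^2}^2$ and
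\[
 \phi(\xx)=\frac1{4\pi^2}\int_{\Sm^4}\partial_sG(\ell_\omega(\xx),\omega)\,d\omega,\qquad
 \lim_{t\to\mp\infty}\int_{|x|>|t|}|\nabla_{t,x}\phi|^2dx=2\|G\|^2_{L^2(\pm s>0)}.
\]
Given $f\in Z$, let $\phi_{t'}$ be the free wave with data $(0,f(t'))$ at time $t'$. Its profile is a fixed multiple of $\int\delta''(s-\ell_\omega(t',x'))f(t',x')dx'$. For a function $m:\Rm\to[0,1]$ let $\phi^m_{t'}$ be the free wave obtained by multiplying this profile by $m(s)$. Define
\begin{equation}\label{Gm}
 \Gb_mf(t)=\int_\Rm\phi^m_{t'}(t)\,dt'-\int_t^\infty\phi_{t'}(t)\,dt'.
\end{equation}
Then $\Box\Gb_mf=f$ and, uniformly in $m$,
\begin{equation}\label{Gmbound}
 \|\nabla_{t,x}\Gb_mf\|_{L^\infty L^2}+\|\Gb_mf\|_Y+\|\Gb_mf\|_{L^4}\lesssim\|f\|_Z.
\end{equation}
We write $\Gb$ for $\Gb_m$ with $m=\one_{s>0}$. A similar operator is used in \cite{CL}.

\begin{lemma}\label{G}
Let $f\in Z$. In $\Omega_0$, the function $\Gb f$ is the only solution of $\Box w=f$ with data in $\dot H^1\times L^2$ that satisfies \eqref{nonrad} with $R=0$. Moreover $\|\Gb f\|_{X(0)}\lesssim\|f\|_{Z(\Omega_0)}$.
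\end{lemma}
\begin{proof}
As $t\to\pm\infty$, $\Gb f$ approaches a free wave whose profile is supported in $\pm s\ge0$. This gives \eqref{nonrad}. The difference of two solutions as in the statement agrees in $\Omega_0$ with a free wave whose profile vanishes, which gives uniqueness. In particular only $\one_{\Omega_0}f$ matters.

By \eqref{Gmbound} it remains to bound the $L^3$ term. At time $t$ the set $\{0<\rho<s\}$ is an annulus of thickness at most $\min\{s,s^2/|t|\}$. The integral of $|w|^3$ over any sphere centred at the origin is at most $3\int|w|^2|\nabla w|dx$. Therefore
\[
 \|w\|^3_{L^3(0<\rho<s)}\lesssim\int\min\{s,s^2/|t|\}\|\nabla w(t)\|_{L^2}\|w(t)\|^2_{L^4}dt\lesssim s^{3/2}\|\nabla w\|_{L^\infty L^2}\|w\|^2_{L^4}.\qedhere
\]
\end{proof}

\paragraph{Legendre functions} The Legendre polynomials $\Ps_n$ satisfy the addition formula
\begin{equation}\label{addition}
 \frac12\Ps_n\big(zz'+\sqrt{1-z^2}\sqrt{1-z'^2}\cosh d\big)=\frac1{2n+1}\sum_{|k|\le n}p_n^{|k|}(z)p_n^{|k|}(z')e^{kd}.
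\end{equation}
Taking $d=0$ and $z=z'$ gives $|p_n^k|^2\le n+1/2$. We also have
\begin{equation}\label{EMN}
 \sqrt{1-z^2}\,|p_n^k(z)|^2\lesssim1+k,\qquad |(p_n^k)'(0)|^2\lesssim n^2(1+k).
\end{equation}
The first bound is the case $\alpha=\beta=k$ of the Erd\'elyi--Magnus--Nevai inequality \cite{EMN}: orthonormal Jacobi polynomials with $\alpha,\beta\ge-1/2$ satisfy $(1-z)^{\alpha+1/2}(1+z)^{\beta+1/2}p(z)^2\lesssim2+\sqrt{\alpha^2+\beta^2}$. The second follows from the first and from $|(p_n^k)'(0)|^2=(n-k)(n+k+1)|p_n^{k+1}(0)|^2$.

\paragraph{Two known inequalities} The first is due to Christ--Kiselev \cite{CK}. Let $\Tb:L^p\to L^q$ be bounded, with $p<q$, and let $(A_s)$ be a countable nested family of measurable sets. Then $\|\sup_s|\Tb(\one_{A_s}f)|\|_{L^q}\lesssim_{p,q}\|\Tb\|\|f\|_{L^p}$.

The second is a case of the uniform Sobolev inequality of Kenig--Ruiz--Sogge \cite{KRS}. If $Q$ is a nondegenerate real quadratic form on $\Rm^6$, of any signature, then $\|\Psi\|_{L^3}\lesssim_Q\|(Q(D)+\zeta)\Psi\|_{L^{3/2}}$ for all Schwartz functions $\Psi$, uniformly in $\zeta\in\mathbb C$.

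\begin{lemma}\label{ultra}
Let $\Phi$ be a finite sum of products of a spherical harmonic of degree $n$ on $\Sm^2$ and one of degree $n-1$ on $\Sm^4$, where $n\ge1$ varies. Then $\|\Phi\|_{L^3(\Sm^2\times\Sm^4)}\lesssim\|\Phi\|_{H^{1/2}(\Sm^2\times\Sm^4)}$.
\end{lemma}
\begin{proof}
Let $Q(D)=\Delta_{\Rm^4}-\Delta_{\Rm^2}$. Subtracting the resolvents at $\zeta=\pm iN$, we see that $N(Q(D)^2+N^2)^{-1}$ maps $L^{3/2}$ to $L^3$ uniformly in $N>0$. By the $TT^*$ argument, $\|\Psi\|_{L^3}\lesssim N^{-1/2}\|(Q(D)+iN)\Psi\|_{L^2}$. Apply this to the Littlewood--Paley piece of frequency $N\ge1$ and sum the squares. We obtain
\begin{equation}\label{flatultra}
 \|\Psi\|_{L^3(\Rm^6)}\lesssim\|\Psi\|_{H^{1/2}}+\|Q(D)\Psi\|_{H^{-1/2}}.
\end{equation}
Since $(n-1)(n+2)+2=n(n+1)$, we have $(\Delta_{\Sm^4}-\Delta_{\Sm^2}-2)\Phi=0$. This operator is the conformal Laplacian of the metric $g_{\Sm^4}-g_{\Sm^2}$, whose scalar curvature is $10$. Write points of the two spheres as $(\xi_0,\xi')$ and $(\theta_0,\theta')$. In the chart $(\xi',\theta')/(\xi_0+\theta_0)\in\Rm^2\times\Rm^4$ the metric is $(\xi_0+\theta_0)^2$ times the flat one. Hence $\Psi=(\xi_0+\theta_0)^2\Phi$ solves $Q(D)\Psi=0$. For a cut-off function $\chi$, the expression $Q(D)(\chi\Psi)$ is of first order in $\Psi$, so \eqref{flatultra} gives $\|\chi\Psi\|_{L^3}\lesssim\|\Phi\|_{H^{1/2}}$. Finitely many rotated copies of $\{\chi=1\}$ cover $\Sm^2\times\Sm^4$.
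\end{proof}

\section{Linear Expansions at Infinity}

In Sections 3--5 all sources vanish outside $\Omega_0$. We use the coordinates $\sigma=\log\rho$, $z=t/|x|$, $\theta=x/|x|$ on $\Omega_0$ and put $\Sigma=(-1,1)\times\Sm^4$. Then $d\xx=|x|^6d\sigma dzd\theta$, and
\begin{equation}\label{mode}
 |x|^4\,\Box\big(|x|^{-2}\psi(\sigma,z)\Ys_{n,j}\big)=\Big(\partial_z(1-z^2)\partial_z\psi-\frac{\partial_\sigma^2\psi}{1-z^2}+n(n+1)\psi\Big)\Ys_{n,j}.
\end{equation}
In particular $\Box e^\pm_{k,n,j}=0$. At fixed $t$ we have $d|x|=\sqrt{1-z^2}\,d\rho$. Thus \eqref{EMN} gives, for every $t$,
\begin{equation}\label{slice}
 \Big\|\sum_{n,j}c_{n,j}e^\pm_{k,n,j}(t)\Big\|^2_{L^2_x(a<\rho<b)}\lesssim(1+k)\int_a^b\rho^{\pm2k}d\rho\ \sum_{n,j}|c_{n,j}|^2.
\end{equation}

\begin{lemma}\label{homog}
If $h\in\Hc_k$, then $\|h\|_{X(r)}\lesssim4^kr^{-k-1/2}\|h\|_k$. In addition, for all $\tau\in\Rm$,
\begin{equation}\label{hL3}
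 \|\rho^\tau h\|_{L^3(a<\rho<b)}\lesssim\Big(\int_a^b\rho^{3(\tau-k)}\frac{d\rho}\rho\Big)^{1/3}\|h\|_k.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $h$ is a finite sum. If $(z,\varphi)$ are the height and longitude on $\Sm^2$, then $e^{ik\varphi}p_n^{|k|}(z)$ is a spherical harmonic of degree $n$. Lemma \ref{ultra} therefore bounds $\sum c_{n,j}p_n^k\Ys_{n,j}$ in $L^3(\Sigma)$ by $C\|h\|_k$. This proves \eqref{hL3}. By \eqref{EMN} we also have $\|\nabla_{t,x}h(0)\|_{L^2(|x|>1/2)}\lesssim4^k\|h\|_k$.

By homogeneity and dyadic summation, it remains to bound $h$ in $L^a_tL^b_x(1<\rho<2)$ for $(a,b)=(7/3,14/3)$ and $(a,b)=(4,4)$. Since $a,b\ge2$, the Littlewood--Paley inequality on $\Sm^4$ (see \cite{Str}) reduces this to the case in which only indices $n\simeq N$ occur. Let $\|c\|$ be the $\ell^2$ norm of the coefficients.

Take $\chi\in C_c^\infty(1/2,4)$ equal to $1$ on $[1,2]$. As $h$ is homogeneous,
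\[
 \Box(\chi(\rho)h)=-\big(\chi''+(1-2k)\chi'/\rho\big)h.
\]
By \eqref{slice}, the norm of the right hand side in $Z(|t|\le N)$ is $\lesssim4^kN\|c\|$. The Strichartz estimates give the required bound for $|t|\le N$.

For $|t|\ge N$, the slice $\{1<\rho<2\}$ has volume $\lesssim|t|^3$. Bernstein's inequality on $\Sm^4$ and the bound $|p_n^k|\lesssim N^{1/2}$ yield
\[
 \|h(t)\|_{L^b(1<\rho<2)}\lesssim|t|^{-2+3/b}N^{5/2-4/b}\|c\|.
\]
The $L^a(|t|\ge N)$ norm of this is $\lesssim N^{1/2+1/a-1/b}\|c\|\le N\|c\|$.
\end{proof}

For $f\in Z$ supported where $\rho$ is bounded, define the \emph{moments}
\[
 \Hb_kf=\sum_{n,j}\frac1{2n+1}\Big(\int_{\Omega_0}f\,e^+_{k,n,j}\,d\xx\Big)e^-_{k,n,j}.
\]

\begin{lemma}\label{moments}
If $f$ is supported in $\{\rho\le r\}$, then $\|\Hb_kf\|_k\lesssim r^{k+1/2}\|f\|_Z$. Conversely, given $k\ge0$ and $r>0$, there are linear maps $\Jb_i:\Hc_i\to Z$, $0\le i\le k$, such that $\Jb_ih$ is supported in $\{\rho\le r\}$ and
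\[
 \Hb_{i'}\Jb_ih=\delta_{ii'}h\quad(0\le i'\le k),\qquad\|\Jb_ih\|_Z\lesssim_kr^{-i-1/2}\|h\|_i.
\]
\end{lemma}
\begin{proof}
The first claim is dual to \eqref{slice}. For the second we may take $r=1$ by scaling. By \eqref{EMN} there is $z_0=z_0(k)<1$ such that $a_{n,i}:=\int_{-z_0}^{z_0}|p_n^i|^2dz\ge1/2$ for all $i\le k$ and $n\ge i$. Choose $\chi_i\in C_c^\infty(-1,0)$ with $\int e^{i'\sigma}\chi_i\,d\sigma=\delta_{ii'}$ for $0\le i'\le k$. If $h$ has coefficients $c_{n,j}$, set
\[
 \Jb_ih=|x|^{-4}\chi_i(\sigma)\one_{|z|\le z_0}\sum_{n,j}\frac{2n+1}{a_{n,i}}c_{n,j}\,p_n^i(z)\Ys_{n,j}(\theta).
\]
This function has the required moments. It is supported in a fixed compact subset of $\Omega_0$, and its $L^2$ norm is $\lesssim_k\|h\|_i$.
\end{proof}

By a \emph{test source} we mean a finite sum of terms $f_{n,j}(t,|x|)\Ys_{n,j}$ which are smooth and compactly supported in $\Omega_0$. For $k\in\mathbb Z$ define an operator on functions on $\Sigma$ by
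\[
 \Pi_kg=\sum_{n\ge\max\{|k|,1\}}\sum_j\frac1{2n+1}\big\langle g,p_n^{|k|}\Ys_{n,j}\big\rangle\,p_n^{|k|}\Ys_{n,j}.
\]
For an integer $\kappa\ge0$ put $\Kb_\kappa=\Gb-\sum_{0\le k<\kappa}\Hb_k$.

\begin{lemma}\label{kernel}
Let $f$ be a test source and $g=|x|^4f$. Then at each $\xx\in\Omega_0$,
\begin{equation}\label{kernelformula}
\begin{aligned}
 |x|^2\Kb_\kappa f(\xx)=|x|^2\Wb(\one_{D_{\rho(\xx)}}f)(\xx)&+\int_{-\infty}^\sigma\sum_{k\ge\kappa}e^{k(\sigma'-\sigma)}\Pi_kg(\sigma')\,d\sigma'\\
 &-\int_\sigma^\infty\sum_{k<\kappa}e^{k(\sigma'-\sigma)}\Pi_kg(\sigma')\,d\sigma',
\end{aligned}
\end{equation}
where the last sum includes the negative integers.
\end{lemma}
\begin{proof}
For $k\ge0$ we have $|x|^2\Hb_kf=\int_\Rm e^{k(\sigma'-\sigma)}\Pi_kg(\sigma')d\sigma'$. It is therefore enough to treat $\kappa=0$ and a single harmonic $\Ys_{n,j}$, which we suppress. In this proof $r=|x|$. The equation $\Box(r^{-2}\psi)=f$ becomes
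\[
 \psi_{tt}-\psi_{rr}+n(n+1)r^{-2}\psi=r^2f,\qquad|t|<r,
\]
and $r^2f\,dtdr=g\,d\sigma dz$. Put
\[
 \zeta=\frac{r^2+r'^2-(t-t')^2}{2rr'}=zz'+\sqrt{1-z^2}\sqrt{1-z'^2}\cosh(\sigma'-\sigma).
\]
By \eqref{addition}, $\frac12\Ps_n(\zeta)$ is the kernel of $\sum_{k\in\mathbb Z}e^{k(\sigma'-\sigma)}\Pi_k$. By \eqref{mode}, $\Ps_n(\zeta)$ solves the homogeneous equation. It equals $1$ when $|t-t'|=|r-r'|$, so it is the Riemann function. Every point causally between two points of $\Omega_0$ lies in $\Omega_0$. Hence, for sources and points in $\Omega_0$, Riemann's formula shows that the map $g\mapsto r^2\Wb f$ has kernel $\frac12\Ps_n(\zeta)\one_{|t-t'|>|r-r'|}$.

Exchanging the roles of $t$ and $r$ in Riemann's formula, we see that
\[
 \psi=-\frac12\iint_{r'-r>|t-t'|}\Ps_n(\zeta)\,g\,d\sigma'dz'+\sum_{k\ge0}\int_\Rm e^{k(\sigma'-\sigma)}\Pi_kg(\sigma')\,d\sigma'
\]
also solves the inhomogeneous equation. Note that $\rho^{\pm k}p_n^k(z)$ is $r^{\pm k}$ times a polynomial in $z$. For large $r$ the first term vanishes, so $\nabla_{t,r}(r^{-2}\psi)=O(r^{-3})$ and $r^{-2}\psi=O(r^{-2})$, uniformly in $|t|<r$. For small $r$ the first integral covers the whole support of $g$. Then only the terms with $k<0$ survive, so $\nabla_{t,r}(r^{-2}\psi)=O(r^{-2})$ and $r^{-2}\psi=O(r^{-1})$. Thus $r^{-2}\psi$ has finite energy data and no radiation in $\Omega_0$. By Lemma \ref{G} it equals $\Gb f$.

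Finally, $r'-r>|t-t'|$ implies $\rho'>\rho$, and $r-r'>|t-t'|$ implies $\rho'<\rho$. Hence
\[
 \one_{r'-r>|t-t'|}=\one_{\rho'>\rho}\,(1-\one_{|t-t'|>|r-r'|})\quad\hbox{a.e.}
\]
Inserting this in the formula for $\psi$ gives \eqref{kernelformula}.
\end{proof}

In particular, if $f\in Z$ is supported in $\{\rho\le r\}$, then
\begin{equation}\label{series}
 \Gb f=\sum_{k\ge0}\Hb_kf\qquad\hbox{in }D_r.
\end{equation}
For test sources this is \eqref{kernelformula}. By Lemmas \ref{homog} and \ref{moments}, the series converges in $X(8r)$ and in $L^3_{\rm loc}(D_r)$, and depends continuously on $f$. The general case follows by density.

For $\nu>0$ we write $[f]_\nu=\sup_{r>0}r^\nu\|f\|_{Z(D_r)}$.

\begin{proposition}\label{multipole}
Let $f\in Z$ and $[f]_\nu<\infty$, where $\nu>0$ and $\nu-1/2\notin\mathbb Z$. For $k<\nu-1/2$ the limit $\Hb_kf=\lim_{r\to\infty}\Hb_k(\one_{\rho\le r}f)$ exists in $\Hc_k$. For all $r>0$,
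\[
 \|\Hb_k(\one_{D_r}f)\|_k\lesssim_\nu r^{k+1/2-\nu}[f]_\nu,\qquad
 \Big\|\Gb f-\sum_{0\le k<\nu-1/2}\Hb_kf\Big\|_{X(r)}\lesssim_\nu r^{-\nu}[f]_\nu.
\]
\end{proposition}
\begin{proof}
The existence of the limit and the first bound follow by applying Lemma \ref{moments} on dyadic shells. Now write $f=f'+f''$ with $f''=\one_{D_{r/8}}f$. In $D_r$ the function to be estimated equals
\[
 \Gb f''-\sum_{k<\nu-1/2}\Hb_kf''+\sum_{k>\nu-1/2}\Hb_kf'.
\]
For $k>\nu-1/2$, summing over the dyadic shells inside $\{\rho\le r/8\}$ gives $\|\Hb_kf'\|_k\lesssim_\nu8^{-k}r^{k+1/2-\nu}[f]_\nu$. Lemmas \ref{G} and \ref{homog} finish the proof.
\end{proof}

\section{A Carleman Estimate}

The constants in Proposition \ref{multipole} depend on $\nu$. To exclude vanishing of infinite order we need a uniform estimate.

\begin{theorem}\label{carleman}
There is an absolute constant $C$ with the following property. Let $\kappa\ge1$ be an integer and $\tau=\kappa-1/2$. If $f\in Z$ and $[f]_\kappa<\infty$, then
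\[
 \|\rho^\tau\Kb_\kappa f\|_{L^3(\Omega_0)}\le C\|\rho^\tau f\|_{L^{3/2}(\Omega_0)}.
\]
\end{theorem}
\begin{proof}
Assume that the right hand side is finite. Truncate $f$ to $\{\rho\le r\}$, and approximate the truncation, in $Z$ and in $\rho^{-\tau}L^{3/2}$, by test sources supported there. By the continuity of $\Gb$ and $\Hb_k$ and Fatou's lemma, it suffices to consider test sources. We estimate the terms of \eqref{kernelformula} separately.

\emph{The first term.} We have
\[
 \Big(\frac\rho{\rho'}\Big)^\tau\one_{\rho'>\rho}=\one_{\rho'>\rho}-\int_1^\infty\tau\lambda^{-\tau-1}\one_{\rho'>\lambda\rho}\,d\lambda,\qquad\int_1^\infty\tau\lambda^{-\tau-1}d\lambda=1.
\]
Therefore
\[
 \rho(\xx)^\tau|\Wb(\one_{D_{\rho(\xx)}}f)(\xx)|\le2\sup_{s>0}|\Wb(\one_{D_s}\rho^\tau f)(\xx)|.
\]
By the kernel formula for $\Wb$, the expression under the supremum is continuous in $s$, so we may restrict to rational $s$. Since $\Wb:L^{3/2}\to L^3$, the Christ--Kiselev theorem gives the desired bound.

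\emph{The other two terms.} Note that $\|w\|_{L^3(\Omega_0)}=\||x|^2w\|_{L^3(\Rm\times\Sigma)}$ and $\|f\|_{L^{3/2}(\Omega_0)}=\||x|^4f\|_{L^{3/2}(\Rm\times\Sigma)}$. After conjugation by $e^{\tau\sigma}$, these terms are convolutions in $\sigma$ with the operator kernels
\[
 \Tb_d^\pm=\sum_{\pm(k-\tau)>0}e^{-d|k-\tau|}\Pi_k,\qquad d=|\sigma-\sigma'|.
\]
By the Hardy--Littlewood--Sobolev inequality on $\Rm$, it is enough to prove
\begin{equation}\label{Td}
 \|\Tb_d^\pm\|_{L^{3/2}(\Sigma)\to L^3(\Sigma)}\lesssim d^{-2/3}.
\end{equation}
We have $\Tb_d^\pm=\mathbf A\mathbf A^*$, where $\mathbf A$ acts on finitely supported sequences by
\[
 \mathbf Ac=\sum_{\pm(k-\tau)>0}e^{-d|k-\tau|/2}\Phi_k,\qquad\Phi_k=\sum_{n,j}\frac{c_{k,n,j}}{\sqrt{2n+1}}\,p_n^{|k|}\Ys_{n,j}.
\]
Lemma \ref{ultra} applies to $\Phi=\sum_ke^{ik\varphi}\Phi_k$ and gives $\|\Phi\|_{L^3(d\varphi dzd\theta)}\lesssim\|c\|_{\ell^2}$. Moreover
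\[
 \mathbf Ac=\frac1{2\pi}\int_{-\pi}^\pi\mu(\varphi)\Phi(\varphi,\cdot)\,d\varphi,\qquad\mu(\varphi)=\sum_{\pm(k-\tau)>0}e^{-d|k-\tau|/2-ik\varphi}.
\]
As $\tau$ is a half-integer, summing the geometric series gives
\[
 |\mu(\varphi)|=\tfrac12\big(\sinh^2(d/4)+\sin^2(\varphi/2)\big)^{-1/2}\lesssim(d+|\varphi|)^{-1}.
\]
Thus $\|\mu\|_{L^{3/2}}\lesssim d^{-1/3}$, and H\"older's inequality yields $\|\mathbf Ac\|_{L^3(\Sigma)}\lesssim d^{-1/3}\|c\|_{\ell^2}$. This proves \eqref{Td}.
\end{proof}

\section{The Characteristic Waves}

We now prove Theorem \ref{main}. By Lemma \ref{G}, $u\in\Nc_P$ if and only if there is $f_u\in Z$ such that $u=\Gb f_u$ and $f_u=F(t,x,u)$ in $D_P$. In this section constants may depend on $k$, on $\gamma$ and on the solutions. The first step adapts a recursion argument from \cite{LSW}.

\begin{lemma}\label{decay}
If $u\in\Nc_P$, then $\|u\|_{X(r)}\lesssim r^{-1/2}$ for $r\gg1$.
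\end{lemma}
\begin{proof}
The function $S(r)=\|u\|_{Y(D_r)}$ decreases to zero. Split $f_u$ at $\rho=r\ge\max\{P,8\}$. Using \eqref{series} for the inner part and Lemma \ref{G} for the outer part, we find $C\ge1$ with
\[
 S(r^2)\le Cr^{-1/2}+CS(r)^{7/3}.
\]
Choose $r_0$ so large that $S(r_0)\le(2C)^{-3}$, that $Cr_0^{-1/4}\le1/2$, and that the number $a$ defined by $r_0^{-a}=(2C)^{-3}$ is at most $1/8$. By induction $S(r)\le r^{-a}$ for $r=r_0^{2^j}$. Hence $S(r)\le r^{-a/2}$ for $r\ge r_0$.

If $S(r)\lesssim r^{-b}$, then $[f_u]_\nu<\infty$ for all $\nu\le7b/3$. For such $\nu$ with $\nu-1/2\notin\mathbb Z$, Proposition \ref{multipole} gives $\|u\|_{X(r)}\lesssim r^{-\min\{\nu,1/2\}}$. Finitely many repetitions prove the lemma.
\end{proof}

\begin{proof}[Proof of part (a)]
Let $f=f_u-f_v$ and $w=\Gb f$, so that $w=u-v$ in $D_P$. By Lemma \ref{decay},
\begin{equation}\label{gain}
 \|f\|_{Z(D_r)}\lesssim r^{-2/3}\|w\|_{X(r)},\qquad r\gg1.
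\end{equation}

\emph{Step 1. The first nonzero moment.} Suppose that
\begin{equation}\label{induction}
 \|w\|_{X(r)}\lesssim r^{-k-1/2},\qquad\Hb_if=0\quad\hbox{for }0\le i<k.
\end{equation}
This holds for $k=0$. By \eqref{gain} we have $[f]_{k+7/6}<\infty$, so Proposition \ref{multipole} gives \eqref{expansion} with $h=\Hb_kf$. If $h\ne0$ we are done, and the pair $(k,h)$ is unique by homogeneity. If $h=0$, then \eqref{expansion} and \eqref{gain} give $[f]_{k+11/6}<\infty$. Thus $\|w-\Hb_{k+1}f\|_{X(r)}\lesssim r^{-k-11/6}$, and \eqref{induction} holds for $k+1$.

\emph{Step 2. Not all moments vanish.} Assume that \eqref{induction} holds for every $k$. We show that $w=0$ in $D_P$, contrary to the hypothesis. The $L^3$ part of the $X$ norm shows that $\rho^\tau w\in L^3(\Omega_0)$ for all $\tau\ge0$. In $D_P$ we have
\[
 |f|\le V|w|,\qquad V=\gamma(|u|^{4/3}+|v|^{4/3})\in L^3(D_P).
\]
Let $P_*\in[P,\infty]$ be the infimum of those $r\ge P$ for which $w=0$ a.e.\ in $D_r$, and suppose that $P_*>P$. Choose $P_1\in(P,P_*)$ with $C\|V\|_{L^3(P_1<\rho<P_*)}\le1/2$, where $C$ is the constant in Theorem \ref{carleman}.

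Write $f=f_0+f_1$ with $f_1=\one_{D_P}f\in L^{3/2}$. All moments of $f$ vanish, so \eqref{series} gives
\[
 w=\Kb_\kappa f=\Kb_\kappa f_1+\sum_{k\ge\kappa}\Hb_kf_0\qquad\hbox{in }D_P.
\]
Let $\tau=\kappa-1/2$. By Theorem \ref{carleman}, \eqref{hL3} and Lemma \ref{moments},
\[
 \|\rho^\tau w\|_{L^3(D_{P_1})}\le\frac12\|\rho^\tau w\|_{L^3(D_{P_1})}+CP_1^\tau\|f_1\|_{L^{3/2}}+C'\sum_{k\ge\kappa}P_1^{\tau-k}P^{k+1/2}\|f_0\|_Z,
\]
where $C'$ is absolute. Hence $\|(\rho/P_1)^\tau w\|_{L^3(D_{P_1})}$ stays bounded as $\kappa\to\infty$. This forces $w=0$ in $D_{P_1}$, which contradicts $P_1<P_*$.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $P'>P$ be large, and take the maps $\Jb_i$ of Lemma \ref{moments} with $r=P'$. For a function $w$ on $D_{P'}$ put
\begin{gather*}
 \|w\|_*=\sup_{r\ge P'}(r/P')^{k+1/2}\|w\|_{Y(D_r)},\qquad N(w)=\one_{D_{P'}}\big(F(t,x,v+w)-F(t,x,v)\big),\\
 f[w]=N(w)+\Jb_kh-\sum_{i=0}^k\Jb_i\Hb_iN(w).
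\end{gather*}
Let $\nu=k+7/6$ and $\|w\|_*,\|\tilde w\|_*\le\delta$. By Lemma \ref{decay},
\[
 [N(w)-N(\tilde w)]_\nu\lesssim(P')^\nu\,\varepsilon\,\|w-\tilde w\|_*,\qquad\varepsilon=\big((P')^{-1/2}+\delta\big)^{4/3}.
\]
Here and below the constants do not depend on $P'$ or $\delta$. By Proposition \ref{multipole} and Lemma \ref{moments}, $f[w]$ is well defined and $f[w]-f[\tilde w]$ obeys the same bound. By construction $\Hb_if[w]=\delta_{ik}h$ for $i\le k$. Proposition \ref{multipole} now gives
\[
 \|\Gb f[w]-\Gb f[\tilde w]\|_*\lesssim\varepsilon\|w-\tilde w\|_*,\qquad\|\Gb f[0]\|_*\lesssim(P')^{-k-1/2}\|h\|_k.
\]
For small $\delta$ and large $P'$, the map $w\mapsto\Gb f[w]$ is therefore a contraction of the ball $\|w\|_*\le\delta$. Let $w$ be its fixed point and $u=\Gb(f_v+f[w])$. In $D_{P'}$ we have $u=v+w$ and $f_v+f[w]=F(t,x,u)$. So $u\in\Nc_{P'}$, and \eqref{expansion} follows from Proposition \ref{multipole}.
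\end{proof}

\begin{proof}[Proof of part (c)]
Suppose that $h_0,\dots,h_{k-1}$ have been found. By the choice of the reference solutions, or by Lemma \ref{decay} if $k=0$, we have $\|u-u^{h_0,\dots,h_{k-1}}\|_{X(r)}\lesssim r^{-k-1/6}$. Apply (a) in a common domain. The difference is either zero or has a leading term in some $\Hc_{k'}$ with $k'\ge k$. We take $h_k$ to be this term if $k'=k$, and $h_k=0$ otherwise. By homogeneity no other choice is possible.

The sequence of $u^{h_0,\dots,h_k}$ begins with $h_0,\dots,h_k$ by construction. If $u,v\in\Nc_P$ have the same sequence, then $\|u-v\|_{X(r)}$ decays faster than any power of $r$, and (a) gives $u=v$.
\end{proof}

\section{Failure of Uniqueness for Positive Radii}

In this section $F(u)=\pm|u|^{4/3}u$, and we prove Theorem \ref{counter}. By scaling we may assume $R<R'=1$. Fix an integer $T\ge2/R$ and put
\[
 q(\xx)=|x|^2-t^2,\qquad\Bc=[-T,T]\times[-T-3,T+3]^5.
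\]
All norms are taken on the slab $|t|\le T$, and sources are extended by zero. Constants may depend on $T$. The part of the slab where $q\le4$ lies in $\Bc$. We will use the identity
\begin{equation}\label{ray}
 q\big(\xx+s(1,-\omega)\big)=q(\xx)-2s\,\ell_\omega(\xx).
\end{equation}

\paragraph{A smoothing property} Fix a smooth function $m_0:\Rm\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. The next lemma says that a suitable $\Gb_m$ carries almost no singularities towards larger values of $q$.

\begin{lemma}\label{smoothing}
There are $c,A>0$ with the following property. Let $0<\eta<1$ and $m(s)=m_0(s/(c\eta))$. If $f\in Z$ is supported in $\Bc\cap\{q\le Q\}$, then $\Gb_mf$ is smooth in $\Bc\cap\{q>Q+\eta/4\}$. There its derivatives of order at most $6$ are $O(\eta^{-A}\|f\|_Z)$.
\end{lemma}
\begin{proof}
We estimate the kernel at points $\xx,\xx'\in\Bc$ with $q(\xx)-q(\xx')>\eta/4$. Such points satisfy $|\xx-\xx'|\gtrsim\eta$. If $c$ is small, finite speed of propagation allows us to replace the factor $\one_{t'>t}$ in the last term of \eqref{Gm} by $m(t'-t)$. Up to a constant, the kernel is then
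\[
 \int_{\Sm^4}\Big[\big(m(\ell_\omega(\xx))-m(t'-t)\big)\delta'''(\phi)+m'(\ell_\omega(\xx))\,\delta''(\phi)\Big]d\omega,\qquad\phi=\ell_\omega(\xx-\xx').
\]
Both amplitudes vanish when $\ell_\omega(\xx)$ and $t'-t$ are both greater than $c\eta$, or both less than $-c\eta$. So $(t'-t)\ell_\omega(\xx)\le Cc\eta$ on their supports. The spherical gradient $\nabla_\omega\phi$ is the component of $x-x'$ orthogonal to $\omega$. Thus $\xx'=\xx+(t'-t)(1,-\omega)+O(|\phi|+|\nabla_\omega\phi|)$, and \eqref{ray} gives
\[
 \eta/4<q(\xx)-q(\xx')=2(t'-t)\ell_\omega(\xx)+O(|\phi|+|\nabla_\omega\phi|).
\]
For small $c$ we conclude that $|\phi|+|\nabla_\omega\phi|\gtrsim\eta$ on the supports. Insert a smooth cut-off to $|\phi|\ll\eta$, and integrate by parts with the vector field $|\nabla_\omega\phi|^{-2}\nabla_\omega\phi$ until the distributions in $\phi$ become bounded functions. This bounds the kernel, and each of its derivatives in $\xx$, by a power of $\eta^{-1}$.
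\end{proof}

\paragraph{Crossing beams} Next we write a given error, in a weak sense, as the nonlinear term of an almost free wave. Randomness makes it possible to test against arbitrary $L^2$ functions. Let $N=10^6$.

\begin{lemma}\label{beams}
The following holds for all sufficiently large integers $M$. Let $1\le Q_-\le Q_+\le3$, and let $E$ be supported in $\{Q_-\le q\le Q_+\}$ with $\|E\|_{C^1(\Bc)}\le1$. Then there is a random smooth function $b$ on the slab which always satisfies
\[
 \operatorname{supp}b\subset\{Q_--M^{-1}\le q\le Q_++M^{-1}\},\qquad\|b\|_{C^1}\le M^{500},\qquad|\Box b|\le M^{-N},
\]
and such that
\begin{equation}\label{weak}
 \Ex\,|\langle F(b)-E,\psi\rangle|^2\le M^{-2}\|\psi\|^2_{L^2}\qquad\hbox{for all }\psi\in L^2(\Bc).
\end{equation}
\end{lemma}
\begin{proof}
We use the parameters $n=M^3$, $\delta=M^{-30}$ and $\lambda=M^{400}$. Cube roots are real.

\emph{Step 1. The pulse.} Choose $\Gamma\in C_c^\infty(0,1)$ such that $\Theta=\Gamma^{(N)}$ satisfies $\int\Theta^{1/3}\ne0$. To see that this is possible, start with $\Theta(s)=e^s$ on a subinterval, and perturb $\Gamma$ by a nonnegative bump $\Gamma_1$ supported there. The first variation of the integral is $\frac13(\frac23)^N\int e^{-2s/3}\Gamma_1\ne0$.

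Let $g_1$ be a random variable with values $1$ and $-2$, with probabilities chosen so that $\Ex F(g_1)=0$. Then $\Ex g_1^{1/3}>0$. Let $g_2$ be independent of $g_1$ and equal to $\pm\epsilon$ with equal probabilities, so that $\Ex F(g_2)=0$. Taylor's formula gives
\[
 I:=\Ex\iint_{[0,1]^2}F\big(g_1\Theta(s_1)+g_2\Theta(s_2)\big)ds_1ds_2=\pm\frac{14}9\epsilon^2\,\Ex g_1^{1/3}\int\Theta^{1/3}\int\Theta^2+O(\epsilon^{7/3}).
\]
Fix $\epsilon$ so that $I\ne0$.

\emph{Step 2. One pair of beams.} Use the coordinates $s_1=(t+x_1)/2$, $s_2=(t-x_1)/2$ and $y=(x_2,\dots,x_5)$, in which $\Box=\partial_{s_1}\partial_{s_2}-\Delta_y$. Take independent copies $g_{i,l}$ of $g_i$ and set
\[
 A_i(s)=\sum_{l=0}^{\lambda\delta-1}g_{i,l}\,\Theta(\lambda s-l),\qquad i=1,2.
\]
For $j\le N$ the function $A_i$ has a $j$-th primitive $A_i^{(-j)}=O(\lambda^{-j})$ supported in $[0,\delta]$. Fix a nonzero function $a\ge0$ in $C_c^\infty(\Rm^4)$ and put
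\[
 \beta=\sum_{j=0}^N\frac1{j!}\Big(s_2^jA_1^{(-j)}(s_1)+s_1^jA_2^{(-j)}(s_2)\Big)\Delta_y^j\big[a(y/\delta)\big].
\]
Let $\beta^0$ be the term with $j=0$. Both functions are supported within $O(\delta)$ of the two light rays $\{s_i=0,\ y=0\}$. The sum for $\Box\beta$ telescopes, and on bounded sets
\begin{equation}\label{wkb}
 |\beta|\lesssim1,\qquad|\nabla_{t,x}\beta|\lesssim\lambda,\qquad|\beta-\beta^0|\lesssim(\lambda\delta^2)^{-1},\qquad|\Box\beta|\lesssim\delta^{-2}(\lambda\delta^2)^{-N}.
\end{equation}
Since $\Ex F(g_i)=0$, the bounded function $K=\Ex F(\beta^0)$ vanishes unless both $s_1$ and $s_2$ lie in $[0,\delta]$. Thus $K$ is supported within $O(\delta)$ of the origin. Its integral is $c_0\delta^6$, where $c_0=2I\int a^{7/3}\ne0$.

\emph{Step 3. Placing the beams.} Divide $\Bc$ into $O(M^{12})$ cubes $\Cc$ of side $M^{-2}$. In each cube which meets $\operatorname{supp}E$, choose a point $\xx_\Cc=(t,x)\in\operatorname{supp}E$ and a unit vector $e\perp x$. The unit vectors
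\[
 \omega_\pm=-tx/|x|^2\pm q(\xx_\Cc)^{1/2}e/|x|
\]
satisfy $\ell_{\omega_\pm}(\xx_\Cc)=0$ and $|\omega_+-\omega_-|\gtrsim1$. By \eqref{ray}, $q$ is constant on the two lines through $\xx_\Cc$ with directions $(1,-\omega_\pm)$. Let $\Lambda_\Cc$ be a Lorentz transformation of norm $O(1)$ which maps these directions to those of the two rays in Step 2.

Choose independent uniformly distributed points $\xx_1,\dots,\xx_n\in\Bc$ and, independently of them, independent copies $\beta_1,\dots,\beta_n$ of $\beta$. If $E(\xx_i)=0$, put $b_i=0$. Otherwise let $\Cc$ be the cube containing $\xx_i$, and put
\[
 b_i(\xx)=\mu_i\,\beta_i\big(\Lambda_\Cc(\xx-\xx_i)\big),\qquad|\mu_i|^{4/3}\mu_i=\frac{|\Bc|\,E(\xx_i)}{c_0n\delta^6}.
\]
Define $b_i^0$ in the same way from $\beta_i^0$. We set $b=\sum b_i$ if the supports of the $b_i$ in the slab are pairwise disjoint, and $b=0$ otherwise. On the support of $b_i$ we have $q=q(\xx_\Cc)+O(M^{-2})$. Since $|\mu_i|\lesssim M^{78}$, the deterministic claims follow from \eqref{wkb}.

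\emph{Step 4. Proof of \eqref{weak}.} Given $\xx_1$, the supports of $b_1$ and $b_2$ can meet only if $\xx_2$ lies within $O(\delta)$ of one of $O(M^{12})$ planes of dimension two. So the supports fail to be disjoint with probability $\lesssim n^2M^{12}\delta^4=M^{-102}$. When they are disjoint, \eqref{wkb} gives
\[
 F(b)=\sum_iF(b_i)=\sum_iF(b_i^0)+O(\delta^{-8}\lambda^{-1}),\qquad\delta^{-8}\lambda^{-1}=M^{-160}.
\]
It therefore suffices to control the mean and the variance of $\sum_i\langle F(b_i^0),\psi\rangle$.

For the mean, we have
\[
 \Ex\sum_iF(b_i^0)=\sum_\Cc(\one_\Cc E)*K_\Cc,\qquad K_\Cc=(c_0\delta^6)^{-1}K\circ\Lambda_\Cc.
\]
Each $K_\Cc$ has integral $1$, is $O(\delta^{-6})$, and is supported within $O(\delta)$ of the origin. Hence $\|(\one_\Cc E)*K_\Cc-\one_\Cc E\|_{L^2}\lesssim\delta^{1/2}$. So the mean differs from $E$ by $O(M^{12}\delta^{1/2})=O(M^{-3})$ in $L^2$.

For the variance, let $\xi=\langle F(b_1^0),\psi\rangle$ and condition on $\xx_1$. The conditional mean of $\xi$ is $O(n^{-1}\delta^{-6}\int_{|\xx-\xx_1|\lesssim\delta}|\psi|)$. By Young's inequality its second moment is $\lesssim n^{-2}\|\psi\|_{L^2}^2$. The conditional covariance of the values of $F(b_1^0)$ at two points is $O((n\delta^6)^{-2})$. It vanishes unless their $s_1$ coordinates or their $s_2$ coordinates, in the frame $\Lambda_\Cc$, differ by at most $1/\lambda$. By Schur's test the conditional variance of $\xi$ is $\lesssim(n\delta^6)^{-2}\lambda^{-1}\|\psi\|_{L^2}^2$. By independence, the variance of the whole sum is at most
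\[
 n\,\Ex\xi^2\lesssim n^{-1}(1+\delta^{-12}\lambda^{-1})\|\psi\|_{L^2}^2\lesssim M^{-3}\|\psi\|_{L^2}^2.
\]
Altogether the left hand side of \eqref{weak} is $O(M^{-3})\|\psi\|^2_{L^2}$.
\end{proof}

\paragraph{The iteration} Let $\vartheta=10^{-5}$, let $\varepsilon_0>0$ be small, and put
\[
 \varepsilon_{j+1}=\varepsilon_j^{1+\vartheta/2},\qquad\eta_j=2^{-j-2},\qquad Q_j=3-2^{-j}.
\]
Then $Q_{j+1}=Q_j+2\eta_j$. The numbers $\varepsilon_j$ decay doubly exponentially. So if $\varepsilon_0$ is small, any fixed power of $\eta_j^{-1}$ can be absorbed by any fixed positive power of $\varepsilon_j$, uniformly in $j$.

\begin{proof}[Proof of Theorem \ref{counter}]
We construct functions $u_j$ on the slab, supported in $\{q\le Q_j\}$, such that
\begin{itemize}
 \item[(i)] $\Box u_j=F(u_j)+E_j+e_j$, where $\|e_j\|_Z\le\varepsilon_j^{4/3}$;
 \item[(ii)] $E_j$ is supported in $\{Q_j-\eta_j\le q\le Q_j\}$, and $\|E_j\|_{C^1}\le\varepsilon_j$;
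 \item[(iii)] $\|u_j\|_{Y(q\ge Q_j-2\eta_j)}\le\varepsilon_j^{0.9}$;
 \item[(iv)] $u_{j+1}-u_j$ has norm at most $\varepsilon_j^{0.4}$ in $Y$ and in $C([-T,T];\dot H^1\times L^2)$.
\end{itemize}
Fix a ball $\mathcal O\subset\Omega_1\cap\{7/4<q<2\}$ in the slab, and a nonzero $\phi\in C_c^\infty(\mathcal O)$ with $\|\Box\phi\|_{C^1}\le1$. We start with $u_0=\varepsilon_0\phi$, $E_0=\varepsilon_0\Box\phi$ and $e_0=-F(u_0)$. Suppose that $u_j$ has been constructed, and drop the index $j$. By (iv), $\|u\|_Y$ is small.

\emph{Step 1. The linear operator.} Let $V=F'(u)$, and let $m$ be as in Lemma \ref{smoothing}. By \eqref{Gmbound} the operator $V\Gb_m$ has norm at most $1/2$ on $Z$. Take a smooth function $\chi$ of $(q-Q)/\eta$ with $\chi=1$ for $q\le Q+3\eta/2$ and $\chi=0$ for $q\ge Q+2\eta$. For $f$ supported in $\{q\le Q+\eta\}$ define
\[
 \Tb f=[\Box,\chi]\,\Gb_m(1-V\Gb_m)^{-1}f.
\]
The function $(1-V\Gb_m)^{-1}f$ is also supported in $\{q\le Q+\eta\}$. After enlarging $A$, Lemma \ref{smoothing} gives
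\begin{equation}\label{Tbound}
 |\partial^\alpha\Tb f(\xx)|\lesssim\eta^{-A}\|f\|_Z\lesssim\eta^{-A}\|f\|_{L^2},\qquad\xx\in\Bc,\quad|\alpha|\le5.
\end{equation}

\emph{Step 2. Choice of the beams.} Apply Lemma \ref{beams} to $\hat E=E/\varepsilon$ with $M=\lfloor\varepsilon^{-\vartheta}\rfloor>1/\eta$. By \eqref{Tbound}, each functional $f\mapsto\partial^\alpha\Tb f(\xx)$ is given by an $L^2$ function of norm $O(\eta^{-A})$. So \eqref{weak} yields $\Ex\|\Tb(F(b)-\hat E)\|_{H^5(\Bc)}^2\lesssim\eta^{-2A}M^{-2}$. By Chebyshev's inequality and the embedding $H^5(\Bc)\subset C^1(\Bc)$, there is a realization $b$ with
\begin{equation}\label{sample}
 \|\Tb(F(b)-\hat E)\|_{C^1}\lesssim\eta^{-A}M^{-1},\qquad|\langle F(b)-\hat E,\hat E\rangle|\le2M^{-1}\|\hat E\|_{L^2}.
\end{equation}
Put $B=\varepsilon^{3/7}b$. It is supported in $\{Q-2\eta<q<Q+\eta\}$ and satisfies
\[
 F(B)=\varepsilon F(b),\qquad\|B\|_{C^1}\le\varepsilon^{0.42},\qquad|F(B)|\le\varepsilon^{0.98},\qquad|\Box B|\le\varepsilon^2.
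\]

\emph{Step 3. The correction.} Let
\[
 g=F(u+B)-F(u)-F(B)-e-\Box B.
\]
We have $|F(u+B)-F(u)-F(B)|\lesssim|u||B|(|u|+|B|)^{1/3}$. By (iii) this is $O(\varepsilon^{1.46})$ in $Z$, so $\|g\|_Z\lesssim\varepsilon^{4/3}$. Define
\[
 f=F(B)-E+g,\qquad w=\chi\,\Gb_m(1-V\Gb_m)^{-1}f,\qquad u_{j+1}=u+B+w.
\]
Then $\|w\|_Y\lesssim\varepsilon^{0.98}$, and the energy norm of $w$ is $O(\eta^{-1}\varepsilon^{0.98})$. This proves (iv). It also proves (iii) for $u_{j+1}$, because $u_{j+1}=w$ where $q\ge Q+\eta=Q_{j+1}-2\eta_{j+1}$.

Since $\chi=1$ on the supports of $V$ and $f$, we have $\Box w=Vw+f+\Tb f$. Hence $\Box u_{j+1}=F(u_{j+1})+E_{j+1}+e_{j+1}$ with
\[
 E_{j+1}=\Tb f,\qquad e_{j+1}=F(u+B)+F'(u)w-F(u+B+w).
\]
The function $E_{j+1}$ has the required support. By \eqref{Tbound} and \eqref{sample},
\[
 \|E_{j+1}\|_{C^1}\lesssim\eta^{-A}(\varepsilon M^{-1}+\varepsilon^{4/3})\ll\varepsilon_{j+1}.
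\]
Finally $|e_{j+1}|\lesssim|w|(|B|+|w|)(|u|+|B|+|w|)^{1/3}$, so $\|e_{j+1}\|_Z\lesssim\varepsilon^{1.4}\ll\varepsilon_{j+1}^{4/3}$. This closes the induction.

\emph{Step 4. The limit.} By (i), (ii) and (iv), the $u_j$ converge to a solution $u$ of (CP1) on the slab. It is supported in $\{q\le3\}$, and its energy norm and $Y$ norm tend to zero with $\varepsilon_0$. By the small data theory it extends to a global solution with finite $Y$ norm. Its data are supported in $\{|x|\le\sqrt3\}$. Since $(R+T)^2-T^2>3$, the pair $(u,u_t)(\pm T)$ vanishes for $|x|>R+T$. By finite speed of propagation, $u=0$ in $\Omega_R\cap\{|t|\ge T\}$.

It remains to show that $u\ne0$ in $\mathcal O\subset\Omega_1$. Let $B_j,w_j$ be the functions added at step $j$. For $j\ge1$ the function $B_j$ vanishes in $\mathcal O$, so $u=u_0+B_0+\sum_jw_j$ there. The second bound in \eqref{sample}, with $\hat E=\Box\phi\ne0$, gives
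\[
 \|B_0\|_{Y(\mathcal O)}^{7/3}=\|F(B_0)\|_{Z(\mathcal O)}\gtrsim|\langle F(B_0),\Box\phi\rangle|\gtrsim\varepsilon_0.
\]
Therefore $\|u\|_{Y(\mathcal O)}\ge c\varepsilon_0^{3/7}-C\varepsilon_0^{0.98}>0$.
\end{proof}

\section{Solutions with a Pre-compact Orbit}

The following result was proved for radial $F$ and radial solutions in \cite[Section 5]{LSW}. For the focusing equation, solutions which are compact up to scaling and translation are treated in \cite{DKMcompact} under a nondegeneracy assumption. We allow no modulation, but need neither that assumption nor a special form of $F$.

\begin{corollary}
Assume that $F$ does not depend on $t$. Let $u$ be a global solution of (CP1) such that $\{(u,u_t)(t):t\in\Rm\}$ is pre-compact in $\dot H^1\times L^2$. Then $u$ is stationary.
\end{corollary}
\begin{proof}
Let $u^s(t,x)=u(t+s,x)$. By compactness, \eqref{nonrad} holds for $u^s$ with $R=0$, uniformly in $s$. In particular $u^s\in\Nc_0$. The local theory, applied to the closure of the orbit, shows that the family $\{u^s\}$ is pre-compact in $Y(|t|\le T)$ for every $T$. By \eqref{tail} it is pre-compact in $Y(\Omega_0)$. Thus $\|F(x,u^s)\|_{Z(\Omega_0)}$ is bounded, and $\|u^s\|_{Y(D_r)}\to0$ uniformly in $s$. It follows that the constants in Lemma \ref{decay}, and in Step 1 of the proof of Theorem \ref{main}(a), are uniform in $s$. Hence there are constants $C_k$ such that
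\begin{equation}\label{uniform}
 \|h\|_k\le C_k\quad\hbox{whenever }h\in\Hc_k\hbox{ is the leading term of some }u^s-u.
\end{equation}

Suppose that $w=u^s-u$ is nonzero in $\Omega_0$ for some $s$, and let $h\in\Hc_k$ be its leading term. By \eqref{expansion}, $\lambda^{k+2}w(\lambda\xx)\to h$ in $\mathcal D'(\Omega_0)$ as $\lambda\to\infty$. Every time translate of $w$ has the same limit. For a positive integer $l$, the difference $u^{ls}-u$ is a sum of $l$ such translates, so its leading term is $lh$. For large $l$ this contradicts \eqref{uniform}. Therefore all the $u^s$ have the same data, and $u$ is stationary.
\end{proof}

\end{document}
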